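\documentclass[reqno,11pt]{amsart}
\usepackage[top=4cm,bottom=3cm,left=3.2cm,right=3.2cm]{geometry}
\usepackage{enumerate,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}

\title[Stable blow-up profile and minimal blow-up rate]{Supercritical degenerate parabolic-parabolic Keller--Segel system -- stable blow-up profile and minimal blow-up rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe a stable singularity of the parabolic-parabolic Keller--Segel system with porous medium diffusion, for every $n\ge3$ and every $1<m<2-\frac2n$. For an open set of initial data, without symmetry and including data of any mass, the solution blows up at a single point, at the rate $(T-t)^{-1/(2-m)}$ and with an explicit universal profile. No mass concentrates. The singularity is governed by the semilinear heat equation with exponent $1/(m-1)$, and not by the parabolic-elliptic system. We also prove that no solution blows up at a slower rate. For $m>\frac32-\frac1n$, in particular for $\frac{2n}{n+2}<m<2-\frac2n$, this lower bound holds with the sharp constant.
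\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the formation of singularities in the degenerate parabolic-parabolic Keller--Segel system, in dimension $n\ge3$ and with $1<m<2-\frac2n$:
\begin{align}
&\rho_t=\Delta\rho^m-\Div(\rho\nabla c), &&x\in\R^n,\ t>0,\label{e1}\\
&c_t=\Delta c-c+\rho, &&x\in\R^n,\ t>0,\label{e2}\\
&\rho(x,0)=\rho_0(x),\quad c(x,0)=c_0(x), &&x\in\R^n.\label{e3}
\end{align}
Here $\rho$ is the cell density and $c$ is the concentration of the chemical. The mass $M_0=\int\rho\,dx$ does not depend on time. The system is a gradient flow of the free energy
$$
\mathcal F(\rho,c)=\int_{\R^n}\Big(\frac{\rho^m}{m-1}-\rho c+\frac12|\nabla c|^2+\frac12c^2\Big)dx .
$$
In terms of the pressure $u$ and the chemical potential $\mu=\delta\mathcal F/\delta\rho$, equation \eqref{e1} reads
\begin{equation}\label{mu}
\rho_t=\Div(\rho\nabla\mu),\qquad u=\frac m{m-1}\rho^{m-1},\qquad \mu=u-c .
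\end{equation}

Solutions are global for $m>m^*:=2-\frac2n$ \cite{IY,SK}, and for $m=m^*$ below a critical mass \cite{BL}. For $m_c:=\frac{2n}{n+2}<m<m^*$, Wang, Li and Chen \cite{WLC} proved global existence when the free energy and $\|\rho_0\|_{L^{m_c}}$ lie below thresholds given by the mass and the best Sobolev constant. These thresholds agree with the parabolic-elliptic ones of \cite{CW}. The present work starts from the question of what happens to solutions that are not global.

Finite-time blow-up in fully parabolic systems is usually obtained for radial solutions, by the energy method of Winkler \cite{Wi}. See \cite{CS,HIY,CF} for quasilinear and degenerate systems in a ball, \cite{LM} for $m=m^*$, and \cite{LZ} for a recent criterion with linear diffusion. This method works by contradiction and does not describe the singularity. For $m=m^*$, Ishige, Lauren\c{c}ot and Mizoguchi \cite{ILM} showed that radial blow-up is of type II, that is, faster than $(T-t)^{-1}$. For radial solutions of nondegenerate quasilinear systems, Fuest \cite{Fu} bounded the final profile by $C|x|^{-\alpha}$ for certain $\alpha>n$. Precise descriptions are available for linear diffusion, both in the plane \cite{HV2,Sch} and for the parabolic-elliptic system in higher dimensions \cite{SW,NNZ,LiZ}. To our knowledge, neither the rate nor the profile was known for any blow-up solution of \eqref{e1}--\eqref{e3} with $1<m<m^*$.

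We take initial data in
$$
X=\big\{(\rho_0,c_0)\in (L^1\cap L^\infty)(\R^n)\times W^{1,\infty}(\R^n):\ \rho_0\ge0,\ c_0\ge0\big\},
$$
with the norm topology. A \emph{solution} on $[0,T)$ is a pair $(\rho,c)$ such that
$$
0\le\rho\in L^\infty(0,t;L^1\cap L^\infty),\qquad \rho^m\in L^2(0,t;H^1)\qquad\text{for all }t<T,
$$
$c$ is given by Duhamel's formula, and \eqref{e1} with its initial condition holds in the sense of distributions. It is \emph{maximal} if $T=\infty$ or if $\rho$ is unbounded on $\R^n\times(0,T)$. Maximal solutions exist (Lemma \ref{exist}). Our results apply to all of them, so uniqueness is not needed. Throughout,
\begin{equation}\label{const}
p=\frac1{m-1},\quad \beta=\frac1{2-m},\quad \sigma=\beta-1,\quad \kappa=\Big(\frac{m-1}m\Big)^p,\quad \Lambda=\Big(\frac\sigma\kappa\Big)^\sigma .
\end{equation}
Thus $\rho=\kappa u^p$, $\beta=p\sigma$, $\sigma=\frac1{p-1}$ and $\kappa\Lambda^p=\sigma\Lambda=(\frac m{2-m})^\beta$. The condition $m<m^*$ is equivalent to $2\beta<n$.

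Our main result is the following.

\begin{thm}\label{main}
Let $n\ge3$ and $1<m<2-\frac2n$. There are $\gamma>0$ and a nonempty open set $\mathcal O\subset X$ such that every maximal solution with data in $\mathcal O$ has the following properties.
\begin{enumerate}[(i)]
\item $T<\infty$, and there is $a\in\R^n$ such that $\rho$ and $c$ are bounded up to time $T$ outside every neighborhood of $a$.
\item Put
$$
\VV(x,t)=T-t+\frac{(2-m)|x-a|^2}{8\,\big|\log|x-a|\big|}.
$$
Then, as $(x,t)\to(a,T)$,
\begin{align}
\rho(x,t)&=\Big(\frac m{(2-m)\VV(x,t)}\Big)^{\frac1{2-m}}\Big(1+O\big(|\log\VV|^{-1/2}\big)\Big),\label{profile}\\
c(x,t)&=\frac m{m-1}\rho(x,t)^{m-1}\big(1+O(\VV^\gamma)\big).\label{slave}
\end{align}
\end{enumerate}
The set $\mathcal O$ contains smooth compactly supported data of every positive mass. It is dense in $X$ for the distance of $L^{q_1}\times W^{1,q_2}$ whenever $1\le q_1<\frac{n(2-m)}2$ and $1\le q_2<\frac{n(2-m)}m$.
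\end{thm}

\begin{rem}
In particular $(T-t)^\beta\|\rho(t)\|_{L^\infty}\to(\frac m{2-m})^\beta$. By the continuity estimate recalled in Section 2, $\rho(\cdot,t)$ converges locally uniformly on $\R^n\setminus\{a\}$, and its limit satisfies
$$
\rho(x,T)\sim\left(\frac{8m}{(2-m)^2}\,\frac{\big|\log|x-a|\big|}{|x-a|^2}\right)^{\frac1{2-m}}\qquad\text{as }x\to a .
$$
This function is integrable exactly when $m<m^*$. A multiple of it dominates $\rho(\cdot,t)$ near $a$, so no Dirac mass forms. The norm $\|\rho(t)\|_{L^q}$ stays bounded if and only if $q<\frac{n(2-m)}2$. Hence the $L^{m_c}$ norm used in \cite{WLC} diverges when $m\ge m_c$ and stays bounded when $m<m_c$. In the latter case, $\mathcal O$ is dense for the energy distance of $L^m\times H^1$.
\end{rem}

We do not claim that every singularity has this form. However, none develops at a slower rate.

\begin{thm}\label{rate}
Let $n\ge3$ and $1<m\le2-\frac2n$. There is $\delta_0=\delta_0(m,n)>0$ such that every maximal solution with $T<\infty$ satisfies
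\begin{equation}\label{rate1}
\limsup_{t\to T}\,(T-t)^{\frac1{2-m}}\|\rho(t)\|_{L^\infty}\ge\delta_0 .
\end{equation}
If in addition $m>\frac32-\frac1n$, then
\begin{equation}\label{rate2}
\limsup_{t\to T}\,(T-t)^{\beta}\|\rho(t)\|_{L^\infty}\ge\Big(\frac m{2-m}\Big)^{\beta},\qquad
\liminf_{t\to T}\,(T-t)^\sigma\sup_{s\le t}\|c(s)\|_{L^\infty}\ge\Lambda .
\end{equation}
\end{thm}

\begin{rem}
The solutions of Theorem \ref{main} give equality in \eqref{rate2}. Since $\frac32-\frac1n<m_c$, the sharp bound covers the whole range of \cite{WLC}. Since $\beta>1$, every finite-time blow-up is of type II in the sense of \cite{ILM}, with no symmetry assumption. The rate $(T-t)^{-1}$ dictated by the parabolic-elliptic scaling never occurs.
\end{rem}

We now explain the main idea. On a length scale $\ell$, the chemical relaxes in time $\ell^2$, while the density relaxes in time $\ell^2/\rho^{m-1}$. Near a singularity the density is therefore the fast variable, which is the opposite of the parabolic-elliptic approximation. One expects $|\mu|\ll c$, that is, $\rho\approx\kappa c^p$, and then
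\begin{equation}\label{fujita}
c_t\approx\Delta c+\kappa c^p,\qquad p=\frac1{m-1}.
\end{equation}
The exponent $m_c$ corresponds to the Sobolev exponent $p=\frac{n+2}{n-2}$. The profile in Theorem \ref{main} is the well-known profile of \eqref{fujita}, due to Herrero and Vel\'azquez \cite{HV1} and Bricmont and Kupiainen \cite{BK}. Its stability for \eqref{fujita} was proved by Merle and Zaag \cite{MZ1}; see \cite{HNW} for another proof.

There are two key points. First, \eqref{fujita} does not conserve $\int c^p$, so the mass of the growing peak has to be supplied from its surroundings. We show that this only requires $|\mu|\le Cc^{1-\gamma/\sigma}$, by a barrier which is available when $2\beta<n$. Second, that barrier needs sharp control of $c$ in a whole fixed ball, and not only in the self-similar region. We write $c=\Lambda v^{-\sigma}$ and propagate the single pointwise estimate
$$
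D^2v=\frac{I+o(1)}{2\beta|\log v|}
$$
by the maximum principle. This replaces the spectral analysis and the splitting into regions used in \cite{MZ1,MZ2}. For radial decreasing solutions of \eqref{fujita}, Souplet \cite{So} obtained the sharp profile from a first order maximum principle, refining \cite{FM}. Our treatment of the Hessian uses the eigenvector argument familiar from Hamilton's maximum principle for tensors.

Section 2 contains the local theory. Theorem \ref{main} is proved in Section 3 and Theorem \ref{rate} in Section 4.

\section{Local existence and uniform estimates of weak solutions}

We write $\|\cdot\|_\infty$ for the norm of $L^\infty(\R^n)$. Duhamel's formula gives $c\ge0$ and, for $t_0<t$,
\begin{align}
\|c(t)\|_\infty&\le\|c(t_0)\|_\infty+\int_{t_0}^t\|\rho(s)\|_\infty\,ds,\label{D1}\\
\|\nabla c(t)\|_\infty&\le\min\Big\{\|\nabla c(t_0)\|_\infty,\frac{C\|c(t_0)\|_\infty}{\sqrt{t-t_0}}\Big\}+C\int_{t_0}^t\frac{\|\rho(s)\|_\infty}{\sqrt{t-s}}\,ds.\label{D2}
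\end{align}
We use the following known result \cite{DB,PV}. A bounded nonnegative weak solution of
\begin{equation}\label{drift}
\rho_t=\Delta\rho^m-\Div(\rho\,\mathbf b),\qquad \mathbf b\in L^\infty,
\end{equation}
is continuous. Its modulus of continuity depends only on $m$, $n$, the bounds for $\rho$ and $\mathbf b$, and the distance to the parabolic boundary. So, for $0<t_0<t_1<T$, our density is uniformly continuous on $\R^n\times[t_0,t_1]$. Testing \eqref{e1} with cut-off functions shows that mass is conserved and that $\int_{|x|>L}\rho\,dx\to0$ as $L\to\infty$, uniformly for $t\le t_1$. Consequently $\rho\to0$ as $|x|\to\infty$, uniformly on $[t_0,t_1]$.

\begin{lem}\label{short}
Given $K,r,\delta>0$, there is $t_*=t_*(m,n,K,r,\delta)>0$ with the following property. Let $\rho$ solve \eqref{drift} in $B_{2r}\times(0,t_1)$, with $t_1\le t_*$, $0\le\rho\le K$ and $|\mathbf b|\le K$. If $0\le k_-\le\rho_0\le k_+\le K$ in $B_{2r}$, then $k_--\delta\le\rho\le k_++\delta$ in $B_r\times(0,t_1)$.
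\end{lem}

\begin{proof}
We use De Giorgi's iteration. For the lower bound we may assume $k_->\delta$. Put $k_j=k_--\frac\delta2(1-2^{-j})$ and $r_j=r(1+2^{-j})$. Let $\phi_j$ be a standard cut-off function, supported in $B_{r_j}$ and equal to $1$ on $B_{r_{j+1}}$. Define
\begin{gather*}
w_j(\rho)=\min\{(k_j-\rho)_+,\,k_j-k_{j+1}\},\\
\eta_j(\rho)=\int_\rho^\infty w_j(s)\,ds\ge\tfrac12w_j^2,\qquad \Theta_j(\rho)=\int_\rho^\infty ms^{m-1}w_j(s)\,ds .
\end{gather*}
Where $\nabla w_j\neq0$ we have $\rho\ge\delta/2$, so $w_j$ is a Lipschitz function of $\rho^m$. Testing with $-w_j\phi_j^2$, which is justified by Steklov averages as in \cite{AL}, gives
$$
\int\eta_j(\rho(t))\phi_j^2+\iint m\rho^{m-1}|\nabla w_j|^2\phi_j^2\le\iint\Theta_j\,\Delta(\phi_j^2)-\iint\rho\,\mathbf b\cdot\nabla(w_j\phi_j^2).
$$
Let $Y_j$ be the measure of $\{\rho<k_j\}\cap(B_{r_j}\times(0,t_1))$. By Young's inequality,
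$$
\sup_t\int(w_j\phi_j)^2+\iint|\nabla(w_j\phi_j)|^2\le C4^jY_j .
$$
The parabolic Sobolev inequality yields $Y_{j+1}\le C^{j+1}Y_j^{1+2/n}$. Since $Y_0\le|B_{2r}|t_*$, we have $Y_j\to0$ if $t_*$ is small. The upper bound is proved in the same way, with levels increasing from $k_++\delta/2$ to $k_++\delta$.
\end{proof}

The next estimate is uniform in the ratio $\varepsilon$ of the two time scales.

\begin{lem}\label{reg}
Let $\varepsilon,\nu,t_1\in(0,1]$, and let $(\rho,c)$ be a weak solution of
\begin{equation}\label{twospeed}
\varepsilon\rho_t=\Delta\rho^m-\Div(\rho\nabla c),\qquad c_t=\Delta c-\nu c+\rho\qquad\text{in }B_1\times(0,t_1],
\end{equation}
with $K^{-1}\le\rho\le K$ and $|c|\le K$. There are $\alpha\in(0,1)$ and $C$, depending only on $m,n,K$, such that
$$
\|\rho(t_1)\|_{C^{2+\alpha}(B_{1/2})}+\|c(t_1)\|_{C^{2+\alpha}(B_{1/2})}\le C
$$
in each of the following cases:
\begin{enumerate}[(i)]
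\item $t_1=1$;
\item $\|\rho_0\|_{C^4(B_1)}+\|c_0\|_{C^4(B_1)}\le K$.
\end{enumerate}
In case (ii) we also have
$$
\|\rho(t_1)-\rho_0\|_{L^\infty(B_{1/2})}+\|c(t_1)-c_0\|_{C^2(B_{1/2})}\le C(t_1/\varepsilon)^{\alpha/2}.
$$
For fixed $\varepsilon$, the solution satisfies interior estimates of every order. It is smooth up to $t=0$ if its data are smooth.
\end{lem}

\begin{proof}
We apply local linear estimates \cite{LSU,Lie}, shrinking the cylinder at each step. In case (ii) we use their versions up to the initial time. The first equation is treated in the time $s=t/\varepsilon$, on cylinders of unit size. Since $\varepsilon\le1$, a H\"older bound in $(x,t)$ implies the same bound in $(x,s)$.

The right-hand side of the heat equation for $c$ is bounded, so $\nabla c$ is H\"older continuous in $(x,t)$. The equation $\rho_s=\Div(m\rho^{m-1}\nabla\rho-\rho\nabla c)$ is uniformly parabolic. The De Giorgi--Nash theorem and the Schauder estimate in divergence form bound first $\rho$, and then $\nabla\rho$, in a H\"older norm in $(x,s)$. Now $\nabla c$ solves a heat equation with bounded right-hand side, so $D^2c$ is H\"older continuous in $(x,t)$. Finally, the Schauder estimate for
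$$
\rho_s-m\rho^{m-1}\Delta\rho=m(m-1)\rho^{m-2}|\nabla\rho|^2-\nabla\rho\cdot\nabla c-\rho\Delta c
$$
bounds $D^2\rho$ in a H\"older norm in $(x,s)$. This proves the stated bounds. The higher order estimates follow by differentiating and repeating the argument.
\end{proof}

If $(\rho,c)$ solves \eqref{e1}--\eqref{e2} and $0<\nu\le1$, then
\begin{equation}\label{scale}
(\tilde\rho,\tilde c)(y,s)=(\nu^\beta\rho,\nu^\sigma c)(x_0+\sqrt\nu\,y,\ t_0+\nu s)
\end{equation}
solves \eqref{twospeed} with $\varepsilon=\nu^\sigma$, because $(m-1)\beta=\sigma$. In particular, solutions are smooth in $\{\rho>0,\ t>0\}$.

\begin{lem}\label{exist}
Every $(\rho_0,c_0)\in X$ has a maximal solution. There is $t_*>0$, depending only on $m$, $n$ and a bound for $\|\rho_0\|_\infty+\|\nabla c_0\|_\infty$, such that every maximal solution satisfies $T>t_*$ and $\rho\le\|\rho_0\|_\infty+1$ on $[0,t_*]$.
\end{lem}

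\begin{proof}
By Lemma \ref{short}, the bound $\rho\le\|\rho_0\|_\infty+2$ holds for some positive time. As long as it holds, \eqref{D2} bounds $\nabla c$, and Lemma \ref{short} improves it to $\|\rho_0\|_\infty+1$ for $t\le t_*$. The second assertion follows by continuity.

Existence follows from the usual regularization (compare \cite{IY,SK,WLC}). Replace $\rho^m$ by $(\rho+\varepsilon)^m$ and smooth the data. The argument above is uniform in $\varepsilon$, so the classical solutions of the regularized problems are uniformly bounded on $[0,t_*]$. Testing with $(\rho+\varepsilon)^m-\varepsilon^m$ bounds this function in $L^2(0,t_*;H^1)$. The Aubin--Lions argument gives a solution on $[0,t_*]$, and repeated continuation gives a maximal one.
\end{proof}

\section{The stable blow-up profile of weak solutions}

In this section $1<m<2-\frac2n$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $m$ and $n$ unless stated otherwise. For matrices, $|\cdot|$ is the operator norm.

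\subsection{Change of unknowns and initial data}
Define $v>0$ by $c=\Lambda v^{-\sigma}$. Then $\rho=\sigma\Lambda v^{-\beta}(u/c)^p$, and \eqref{e2} becomes
\begin{equation}\label{veq}
v_t=\Delta v-\beta\frac{|\nabla v|^2}v-1+g,\qquad g=1-\frac\rho{\kappa c^p}+\frac v\sigma=1-\Big(1+\frac\mu c\Big)^p+\frac v\sigma .
\end{equation}
Where $\rho>0$, \eqref{mu} gives $u_t=\frac up\Delta\mu+\nabla u\cdot\nabla\mu$, that is,
\begin{equation}\label{mueq}
\mu_t=\frac up\Delta\mu+\nabla c\cdot\nabla\mu+|\nabla\mu|^2-c_t .
\end{equation}
For small $s>0$ let
$$
h(s)=\frac1{2\beta|\log s|}.
$$
This function is increasing, $sh'=2\beta h^2$, and $|h^{(j)}|\le C_jh^2s^{-j}$ for $j\ge1$. For small $R$ and $0<\tau_0\le R^4$, put
$$
V(x)=\tau_0+\tfrac12|x|^2h(\tau_0+|x|^2),\qquad|x|\le4R .
$$

\begin{prop}\label{key}
There is $R_0=R_0(m,n)>0$ such that, for $R\le R_0$ and $K\ge1$, there is $\tau_*=\tau_*(m,n,R,K)>0$ with the following property. For each $\tau_0\le\tau_*$ there is $\delta>0$ such that, if $(\rho_0,c_0)\in X$ satisfies
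\begin{align}
&\|\rho_0-\sigma\Lambda V^{-\beta}\|_{C^4(B_{2R})}+\|c_0-\Lambda V^{-\sigma}\|_{C^4(B_{2R})}\le\delta,\label{H1}\\
&\|\rho_0\|_{L^1(\R^n)}+\|\rho_0\|_{L^\infty(|x|>R)}+\|c_0\|_{W^{1,\infty}(|x|>R)}\le K,\label{H2}
\end{align}
then every maximal solution has properties (i) and (ii) of Theorem \ref{main}.
\end{prop}

The parameters are chosen in the order $R,K,\tau_0,\delta$. The proof occupies Subsections 3.1--3.5.

Write $\varrho=\tau_0+|x|^2$. Then $\frac12h(\varrho)\varrho\le V\le\varrho$, so $h(\varrho)=h(V)(1+O(h(V)|\log h(V)|))$. Differentiation gives
$$
D^2V=h(\varrho)I+O(h(\varrho)^2),\qquad |D^jV|\le CV^{1-j/2}\quad(1\le j\le4).
$$
Moreover $\mu=0$ for the pair $(\sigma\Lambda V^{-\beta},\Lambda V^{-\sigma})$. So, for small $R$ and $\delta$, \eqref{H1} implies that in $B_{2R}$
\begin{align}
&\tfrac12V\le v_0\le2V,\qquad|\mu_0|\le\tfrac12,\qquad|D^2v_0-h(v_0)I|\le\tfrac12h(v_0)^{3/2},\label{I1}\\
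&|D^j\rho_0|\le CV^{-\beta-j/2},\qquad|D^jc_0|\le CV^{-\sigma-j/2}\qquad(0\le j\le4).\label{I2}
\end{align}
Also, uniformly in $\tau_0$,
\begin{equation}\label{Vlow}
V(x)\ge\tfrac12|x|^2h(|x|^2).
\end{equation}
Hence there is $v_R>0$, independent of $\tau_0$, with $v_0\ge2v_R$ for $R/8\le|x|\le2R$. We put $K_1=K+2\sigma\Lambda v_R^{-\beta}$ and assume $8\tau_0\le v_R$.

Since $2\beta<n$, we can fix $\theta,\gamma\in(0,1)$ such that
\begin{equation}\label{theta}
d:=n-2(\beta+1-\theta)>0,\qquad\gamma_1:=\frac{\sigma(1-\theta)-\gamma}\beta>0 .
\end{equation}
Let $\lambda=(\sigma-\gamma)/\theta$ and $A=48\beta$. From now on, $h$ without an argument means $h(v)$. Define
$$
\tau(t)=\min_{\overline B_R}v(\cdot,t),\qquad\zeta=1-\frac\tau v,\qquad
\Phi=h^{3/2}+Ah^2\zeta,\qquad\Psi=\big(v^\theta+\tau^{\theta/\beta}\big)^{-\lambda}.
$$
We will show that the following bounds hold throughout $[0,T)$:
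\begin{align}
&v\le R^2/4\ \text{ in }\overline B_R,\qquad v(0,t)\le\min_{\partial B_R}v(\cdot,t),\label{B1}\\
&|D^2v-hI|\le\Phi\ \text{ in }\overline B_R,\label{B2}\\
&|\mu|\le\Psi\ \text{ in }\overline B_R,\label{B3}\\
&\sup_{|x|\ge R}\rho\le K_1+2.\label{B4}
\end{align}
In Lemmas \ref{first}--\ref{hess} we assume that they hold on $[0,t_1]$ for some $t_1<T$, and we prove that they are strict there. By \eqref{B1}, taking $R_0$ small makes $h$ small, and also makes any fixed positive power of $v$ smaller than any fixed power of $h$. We use this without further comment. In particular,
\begin{equation}\label{sizes}
h^{3/2}\le\Phi\le2h^{3/2},\qquad1\le\Psi\le v^{\gamma-\sigma}.
\end{equation}

\begin{lem}\label{first}
In $\overline B_R\times[0,t_1]$ we have
\begin{align}
&|\mu|\le Cv^\gamma c,\qquad|g|\le Cv^\gamma,\qquad\tfrac12\sigma\Lambda v^{-\beta}\le\rho\le2\sigma\Lambda v^{-\beta},\label{F1}\\
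&|\nabla v|^2\le2(1+C\sqrt h)\,hv\zeta\le3hv\zeta,\label{F2}\\
&v_t=-1+O(h),\qquad\tau'=-1+O(h(\tau)).\label{F3}
\end{align}
Moreover $t_1\le4\tau_0$, $v\ge v_R$ for $R/8\le|x|\le R$, and \eqref{B1} is strict.
\end{lem}

\begin{proof}
The bounds \eqref{F1} follow from \eqref{B3} and \eqref{sizes}. In particular $\rho>0$, so the solution is smooth near $\overline B_R$ for $t>0$. By \eqref{B2}, $v(\cdot,t)$ is strictly convex. By \eqref{B1}, it has a unique minimum point $a(t)$, which lies in $B_R$. The implicit function theorem shows that $\tau$ is $C^1$ for $t>0$, with $\tau'=v_t(a(t),t)$.

Write $x=a(t)+re$ with $|e|=1$, and let $f(s)=v(a(t)+se,t)$ for $0\le s\le r$. Both $f$ and $h(f)$ are increasing. Thus $|D^2v-h(f)I|\le\xi h(f)$ on the segment, where $\xi=2\sqrt{h(v(x,t))}$. Multiplying the resulting bounds for $f''$ by $f'$ and integrating, we get
\begin{equation}\label{ray}
(1-\xi)\int_\tau^{f(s)}h(z)\,dz\le\tfrac12f'(s)^2\le(1+\xi)\int_\tau^{f(s)}h(z)\,dz .
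\end{equation}
Also
$$
|\nabla v(x,t)|\le(1+\xi)\int_0^rh(f(s))\,ds\le\frac{1+\xi}{1-\xi}f'(r).
$$
Since $\int_\tau^vh(z)\,dz\le hv\zeta$, this proves \eqref{F2}. Then \eqref{veq} gives \eqref{F3}, and so $-2\le v_t\le-\frac12$.

It follows that $0<v(0,t_1)\le2\tau_0-t_1/2$, whence $t_1\le4\tau_0$. For $R/8\le|x|\le R$ we get $v\ge2v_R-8\tau_0\ge v_R>2\tau_0\ge v(0,t)$. Finally $v\le v_0\le2V<R^2/4$.
\end{proof}

\subsection{Estimates away from the singularity}

\begin{lem}\label{outer}
If $\tau_0\le\tau_*(m,n,R,K)$, then \eqref{B4} is strict, and \eqref{B2} and \eqref{B3} are strict for $R/2\le|x|\le R$. Moreover,
\begin{equation}\label{cout}
c+|\nabla c|\le C(R,K)\qquad\text{for }|x|\ge R/6 .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{first}, \eqref{H2} and \eqref{B4}, we have $\rho_0\le K_1$ and $\rho\le K_1+2$ for $|x|\ge R/8$. Use a cut-off function to split $c_0$ and $\rho$ into parts supported in $B_{R/7}$ and parts supported outside $B_{R/8}$. The inner parts are bounded in $L^1$ independently of $\tau_0$, by \eqref{I2}, \eqref{Vlow} and conservation of mass. The outer parts are bounded in $W^{1,\infty}$ and in $L^\infty$, respectively. The heat kernel and its gradient are bounded at a fixed distance from the pole, so Duhamel's formula gives \eqref{cout}.

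Now apply Lemma \ref{short} with $r=R/24$, on balls centered at points with $|x|\ge R/4$. Recall that $t_1\le4\tau_0$, and note that $\rho_0\ge2$ in $B_{2R}$. For small $\tau_0$ we obtain
$$
\rho\le K_1+1\quad\text{for }|x|\ge R/4,\qquad\rho\ge1\quad\text{for }R/4\le|x|\le3R/2 .
$$
For $R/2\le|x_0|\le R$ we can therefore apply Lemma \ref{reg}(ii), after the scaling \eqref{scale} with $\nu=R^2/16$. This gives
$$
|\rho-\rho_0|+\sum_{j\le2}|D^j(c-c_0)|\le C(R,K)\,\tau_0^{\alpha/2}\qquad\text{for }R/2\le|x|\le R,
$$
with $\alpha=\alpha(m,n,R,K)>0$. In this annulus $v\ge v_R$. By \eqref{I1}, for small $\tau_0$ we have $|\mu|<1\le\Psi$ and $|D^2v-hI|<h^{3/2}\le\Phi$ there.
\end{proof}

\subsection{Estimate for the chemical potential}

\begin{lem}\label{pot}
Inequality \eqref{B3} is strict.
\end{lem}

\begin{proof}
Otherwise, by \eqref{I1} and Lemma \ref{outer}, one of the functions $\pm\mu-\Psi$ attains its maximum value $0$ at a point of $B_{R/2}\times(0,t_1]$. At that point $\pm\mu_t\ge\Psi_t$, $\pm\nabla\mu=\nabla\Psi$ and $\pm\Delta\mu\le\Delta\Psi$. From \eqref{mueq} and $c_t=-\sigma cv_t/v$ we get
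\begin{equation}\label{touch}
\mathcal M:=\Psi_t-\frac up\Delta\Psi-\nabla c\cdot\nabla\Psi-|\nabla\Psi|^2\le|c_t|\le2\sigma\frac cv .
\end{equation}
We show that this is impossible. Put
$$
b=\tau^{\theta/\beta},\qquad W=v^\theta+b,\qquad y=\frac{v^\theta}W\in(0,1),\qquad\omega=\lambda\theta v^{\theta-1}W^{-\lambda-1}.
$$
Then $\nabla\Psi=-\omega\nabla v$, and
\begin{gather*}
-\Delta\Psi=\omega\Big[\Delta v-\big(1-\theta+(\lambda+1)\theta y\big)\frac{|\nabla v|^2}v\Big],\\
\nabla c\cdot\nabla\Psi=\frac{c\,\omega}p\,\beta\frac{|\nabla v|^2}v,\qquad
|\nabla\Psi|^2=\lambda\theta y\,\Psi\omega\frac{|\nabla v|^2}v\le Cc\,\omega v^\gamma h .
\end{gather*}
Since $v_t<0$ and $\tau'\le-\frac12$,
$$
\Psi_t\ge-\lambda W^{-\lambda-1}b'\ge\frac\omega{2\beta}v^{1-\theta}\,\frac b\tau .
$$
Here $b/\tau=b^{1-\beta/\theta}\ge W^{1-\beta/\theta}=v^{\theta-\beta}y^{\beta/\theta-1}$, because $\theta<\beta$. Thus
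$$
\Psi_t\ge\frac{c\,\omega}{2\beta\Lambda}\,y^{\beta/\theta-1}.
$$
We now insert $\Delta v=nh+O(h^{3/2})$, $u=c(1+O(v^\gamma))$ and \eqref{F2}. With $d$ as in \eqref{theta}, this gives
$$
\mathcal M\ge\frac{c\,\omega}p\Big[\frac p{2\beta\Lambda}y^{\beta/\theta-1}+h\big(d-2(\lambda+1)\theta y-C\sqrt h\big)\Big].
$$
If $2(\lambda+1)\theta y\le d/4$, the second term in the bracket is at least $dh/2$. Otherwise the first term is bounded below by a positive constant, while the second is $O(h)$. In both cases $\mathcal M\ge dc\,\omega h/(2p)$.

Finally, $\tau\le v<1$ implies $W\le2v^{\theta/\beta}$. Since $\lambda\theta=\sigma-\gamma$,
$$
\omega v\ge C^{-1}v^{\theta-(\lambda+1)\theta/\beta}=C^{-1}v^{-\gamma_1}.
$$
Hence $\mathcal M\ge C^{-1}hv^{-\gamma_1}c/v>2\sigma c/v$, which contradicts \eqref{touch}.
\end{proof}

\subsection{Estimates for the second derivatives}

\begin{lem}\label{force}
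We have $|D^2g|\le h^3/v$ in $\overline B_{R/2}\times(0,t_1]$.
\end{lem}

\begin{proof}
Fix $(x_0,t_0)$ in this set and let $\nu=v(x_0,t_0)$. By \eqref{B1}, $B_{\sqrt\nu}(x_0)\subset B_R$. Since $|\nabla\sqrt v|\le\frac12$ and $-2\le v_t\le0$, we have $\nu/4\le v\le5\nu$ in the cylinder $B_{\sqrt\nu}(x_0)\times[(t_0-\nu)_+,t_0]$.

Rescale this cylinder as in \eqref{scale}. By \eqref{F1}, $\tilde\rho$ and $\tilde c$ are bounded above and below by positive constants depending only on $m$ and $n$. If $t_0\ge\nu$, we apply Lemma \ref{reg}(i). If $t_0<\nu$, then \eqref{I1} and \eqref{I2} bound the rescaled initial data in $C^4$, and we apply Lemma \ref{reg}(ii).

The function $\tilde g(y)=g(x_0+\sqrt\nu\,y,t_0)$ equals $1-\tilde\rho/(\kappa\tilde c^{\,p})+\frac\nu\sigma(\Lambda/\tilde c)^{1/\sigma}$. So $\|\tilde g\|_{C^{2+\alpha}(B_{1/2})}\le C$, with $\alpha=\alpha(m,n)$, while $|\tilde g|\le C\nu^\gamma$ by \eqref{F1}. By interpolation,
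$$
\nu|D^2g(x_0,t_0)|=|D^2\tilde g(0)|\le C\nu^{\gamma\alpha/(2+\alpha)}\le h(\nu)^3 .\qedhere
$$
\end{proof}

\begin{lem}\label{hess}
Inequality \eqref{B2} is strict.
\end{lem}

\begin{proof}
Let $\LL=\partial_t-\Delta+\frac{2\beta}v\nabla v\cdot\nabla$. By \eqref{veq} and Lemma \ref{first},
$$
\LL v=-1+g+\beta\frac{|\nabla v|^2}v=-1+O(h).
$$
Using $\LL\phi(v)=\phi'\LL v-\phi''|\nabla v|^2$, we find for $j\in\{1,\frac32,2\}$ that
\begin{equation}\label{Lh}
\LL h^j=-2\beta j\,\frac{h^{j+1}}v+O\Big(\frac{h^{j+2}}v\Big).
\end{equation}
Since $h(\tau)\le h$, we also have
$$
\LL\zeta=-\frac{\tau'}v+\frac{\tau\LL v}{v^2}+\frac{2\tau|\nabla v|^2}{v^3}=\frac{\zeta+O(h)}v,\qquad
|\nabla(h^2)\cdot\nabla\zeta|\le\frac{Ch^4}v .
$$
Therefore
\begin{equation}\label{LPhi}
v\,\LL\Phi\ge-3\beta h^{5/2}+Ah^2\zeta-Ch^3 .
\end{equation}
Differentiating \eqref{veq} twice in the direction of a fixed unit vector $e$ gives
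$$
\LL v_{ee}=-\frac{2\beta}v|\nabla v_e|^2+E+g_{ee},\qquad
E=\beta\Big(\frac{4v_e\nabla v\cdot\nabla v_e+|\nabla v|^2v_{ee}}{v^2}-\frac{2|\nabla v|^2v_e^2}{v^3}\Big).
$$
From $|D^2v|\le2h$ and $|\nabla v|^2\le3hv\zeta$ we obtain $v|E|\le48\beta h^2\zeta=Ah^2\zeta$.

Suppose that equality holds in \eqref{B2} at some point. By \eqref{I1} and Lemma \ref{outer}, this point lies in $B_{R/2}\times(0,t_1]$. There is a unit vector $e$ such that $\nabla v_e=(h\pm\Phi)e$ at that point. With this $e$ and this sign fixed, the function
$$
Z=\pm(v_{ee}-h)-\Phi
$$
is nonpositive in $B_R\times(0,t_1]$ and vanishes at the point. Hence $\LL Z\ge0$ there. On the other hand, Lemma \ref{force} and \eqref{Lh} with $j=1$ give, at the same point,
\begin{align*}
\pm v\,\LL(v_{ee}-h)&\le\mp2\beta\big((h\pm\Phi)^2-h^2\big)+Ah^2\zeta+Ch^3\\
&\le-4\beta h^{5/2}+Ah^2\zeta+Ch^3,
\end{align*}
where we used \eqref{sizes}. Subtracting \eqref{LPhi}, we get $v\,\LL Z\le-\beta h^{5/2}+Ch^3<0$, a contradiction.
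\end{proof}

\subsection{The asymptotic profile}

\begin{proof}[Proof of Proposition \ref{key}]
The inequalities \eqref{B1}--\eqref{B4} are strict at $t=0$. By Lemmas \ref{short} and \ref{reg} they remain strict for a short time. Let $t_1$ be the supremum of the times up to which they are strict, and suppose that $t_1<T$. By continuity, \eqref{B1}, \eqref{B3} and \eqref{B4} hold at $t_1$. Then $\rho(\cdot,t_1)>0$ on $\overline B_R$, so the solution is smooth nearby and \eqref{B2} holds at $t_1$ as well. By Lemmas \ref{first}--\ref{hess}, all four inequalities are strict at $t_1$, and hence slightly beyond. This is a contradiction.

Thus \eqref{B1}--\eqref{B4} hold on $[0,T)$, and $T\le4\tau_0$. Since the solution is maximal, \eqref{F1} and \eqref{B4} force $\tau(t)\to0$ as $t\to T$. By \eqref{F3}, $v(x,t)$ decreases to a limit $v_T(x)$, and
\begin{equation}\label{time}
v(x,t)=v_T(x)+(T-t)\big(1+O(h(v(x,t)))\big).
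\end{equation}

To find $v_T$, we return to \eqref{ray}, with $r=|x-a(t)|$ and $w=v(x,t)-\tau(t)$. We have
$$
(sh(s))'=h(s)(1+2\beta h(s)),\qquad\Big(\sqrt{2s/h(s)}\Big)'=\frac{1-2\beta h(s)}{\sqrt{2sh(s)}} .
$$
Since $\int_\tau^fh(z)\,dz\ge\int_0^{f-\tau}h(z)\,dz$, the first identity and \eqref{ray} give
$$
(1-C\xi)(f-\tau)\,h(f-\tau)\le\tfrac12f'^2\le(1+\xi)(f-\tau)\,h(v(x,t)).
$$
Integrating $ds=df/f'$, with the help of the second identity, we obtain
\begin{equation}\label{dist}
(1-C\xi)\frac{2w}{h(v)}\le|x-a(t)|^2\le(1+C\xi)\frac{2w}{h(w)} .
\end{equation}
Choose $t_j\to T$ such that $a(t_j)$ converges, and call the limit $a$. By Lemma \ref{first}, $|a|\le R/8$. Passing to the limit in \eqref{dist}, we find that $v_T(a)=0$, and that for $x\ne a$
$$
v_T(x)>0,\qquad|x-a|^2=\frac{2v_T}{h(v_T)}\Big(1+O\big(\sqrt{h(v_T)}\big)\Big).
$$
Taking logarithms gives $|\log v_T|=2\big|\log|x-a|\big|+O(\log|\log v_T|)$. Hence
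$$
v_T(x)=\frac{|x-a|^2}{8\beta\big|\log|x-a|\big|}\Big(1+O\big(\sqrt{h(v_T)}\big)\Big).
$$
Together with \eqref{time} and $v_T\le v$, this shows that $v=\VV(1+O(|\log\VV|^{-1/2}))$ in $B_R\times[0,T)$. Now \eqref{profile} and \eqref{slave} follow from $\rho=\sigma\Lambda v^{-\beta}(u/c)^p$ and \eqref{F1}. Property (i) follows from the lower bound on $v$, together with \eqref{F1}, \eqref{B4} and \eqref{cout}.
\end{proof}

\subsection{Compactness argument and the proof of Theorem \ref{main}}
Let $\mathcal O$ be the interior, in $X$, of the set of data all of whose maximal solutions satisfy (i) and (ii). Fix $(\rho_*,c_*)\in X$ and $R\le R_0$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_{3R}$ and supported in $B_{4R}$, with $|\nabla\chi|\le2/R$. Put
$$
(\bar\rho_0,\bar c_0)=\chi\,(\sigma\Lambda V^{-\beta},\Lambda V^{-\sigma})+(1-\chi)(\rho_*,c_*).
$$
By \eqref{Vlow} and $2\beta<n$, there is $K$, independent of $\tau_0$, such that
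$$
\|\bar\rho_0\|_{L^1(\R^n)}+\|\bar\rho_0\|_{L^\infty(|x|>R/2)}+\|\bar c_0\|_{W^{1,\infty}(|x|>R/2)}\le K/2 .
$$
Fix $\tau_0\le\tau_*(m,n,R,K)$. We claim that $(\bar\rho_0,\bar c_0)\in\mathcal O$.

If not, there are maximal solutions $(\rho^j,c^j)$ which violate (i) or (ii) and whose data converge to $(\bar\rho_0,\bar c_0)$ in $X$. By Lemma \ref{exist}, \eqref{D1} and \eqref{D2}, the functions $\rho^j$, $c^j$ and $\nabla c^j$ are uniformly bounded on a common interval $[0,t_*]$. After decreasing $t_*$, Lemma \ref{short} gives $\rho^j\ge1$ in $B_{5R/2}\times(0,t_*]$ for large $j$. By Lemma \ref{reg}, a subsequence converges in $C^\infty_{\rm loc}(B_{5R/2}\times(0,t_*])$.

Testing \eqref{e1} with $(\rho^j)^m$ bounds $\nabla(\rho^j)^m$ uniformly in $L^2(\R^n\times(0,t_*))$. So the limit is a local weak solution with data $(\bar\rho_0,\bar c_0)$. These data are smooth in $B_{3R}$, and therefore the limit is smooth up to $t=0$. Consequently, if $t_2>0$ is small and $j$ is then taken large, $(\rho^j,c^j)(t_2)$ satisfies \eqref{H1}. It also satisfies \eqref{H2}, by conservation of mass, Lemma \ref{short} and Duhamel's formula. Proposition \ref{key}, applied from time $t_2$, gives a contradiction and proves the claim.

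By \eqref{Vlow} and $|\nabla V|\le CV^{1/2}$, we have, uniformly in $\tau_0$,
$$
V^{-\beta}\le C\big(\big|\log|x|\big|/|x|^2\big)^\beta,\qquad
|\nabla V^{-\sigma}|\le C\big(\big|\log|x|\big|/|x|^2\big)^{\sigma+1/2}.
$$
Hence $(\bar\rho_0-\rho_*,\bar c_0-c_*)\to0$ in $L^{q_1}\times W^{1,q_2}$ as $R\to0$, provided that $2\beta q_1<n$ and $(2\sigma+1)q_2<n$. Since $2\sigma+1=\frac m{2-m}$, this is the density assertion.

Finally, the mass of $\chi\sigma\Lambda V^{-\beta}$ tends to zero with $R$, uniformly in $\tau_0$. To reach a given mass, take $c_*=0$, and let $\rho_*$ be a suitable multiple of a fixed smooth function with compact support outside $B_{4R}$. The multiple is bounded, so $K$ can still be chosen independently of $\tau_0$. This completes the proof of Theorem \ref{main}. \qed

\section{The lower bound on the blow-up rate}

In this section $1<m\le2-\frac2n$, and $(\rho,c)$ is any maximal solution with $T<\infty$. We write $G(t)=\|\nabla c(t)\|_\infty$, which is continuous for $t>0$. Recall from Section 2 that, for $k>0$ and $0<t_0<t_1<T$, the set $\{u\ge k,\ t_0\le t\le t_1\}$ is compact and the solution is smooth near it.

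\begin{lem}\label{Qlem}
There is $C=C(m)$ such that, for $0<t_0<t_1<T$,
$$
\sup_{[t_0,t_1]}\|u\|_\infty\le C\Big(1+\|u(t_0)\|_\infty+\sup_{[t_0,t_1]}\|c\|_\infty+\|G\|_{L^2(t_0,t_1)}\Big).
$$
\end{lem}

\begin{proof}
The combination $Q=u-p\log u-c$ diagonalizes the diffusion matrix of the system. Indeed, from $u_t=\frac up\Delta(u-c)+\nabla u\cdot\nabla(u-c)$ and \eqref{e2},
$$
Q_t=\frac up\Delta Q+\Big(1-\frac pu\Big)\nabla u\cdot\nabla Q+\Big(p-1-\frac{p^2}u\Big)\frac{|\nabla u|^2}u+c-\rho .
$$
Fix $u_*\ge2p$ such that $p\log s\le s/2$ and $\kappa s^p\ge s$ for $s\ge u_*$. Define $J>0$ by
$$
J(t)^2=(u_*+\|u(t_0)\|_\infty)^2+8p\int_{t_0}^tG^2\,ds .
$$
We claim that $Q<J$ on $\{u\ge u_*,\ t_0\le t\le t_1\}$. Since $Q<u$ on this set, the claim holds at $t=t_0$ and where $u=u_*$.

At a first point where $Q=J$ we have $u>J$ and $c<u\le\rho$. Moreover $\nabla Q=0$ there, that is, $(1-p/u)\nabla u=\nabla c$, and so $|\nabla u|\le2G$. Hence $J'\le Q_t<4pG^2/J=J'$, which is absurd. It follows that $u\le\max\{u_*,2(J+c)\}$.
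\end{proof}

The sharp constant comes from conservation of mass. It confines the region where $\mu$ is large to a set so small that the density relaxes across it before the chemical can react.

\begin{lem}\label{onesided}
Fix $t_0\in(0,T)$ and $\delta\in(0,1)$, and let $U(t)=\sup_{\R^n\times[t_0,t]}\max\{u,c\}$. There is $C_\delta$, independent of $t_1$, such that for $t_1$ close to $T$
$$
\mu\le\delta U(t_1)+C_\delta U(t_1)^{\frac{p(n-2)}{2n}}\qquad\text{in }\R^n\times[t_0,t_1].
$$
\end{lem}

\begin{proof}
Write $U=U(t_1)$, which tends to infinity as $t_1\to T$. We may assume that $U\ge1$ and $\delta U>\|u(t_0)\|_\infty$. Constants in this proof may depend on $\delta$ and on the solution, but not on $t_1$. Applying \eqref{D2} on time intervals of length at most $U^{1-p}$, we get $G^2\le CU^{p+1}$ on $[t_0,t_1]$.

Let $P(s)=\kappa s^p$. For $k\ge\delta U$, put
$$
w=(\mu-k)_+,\qquad\eta=\int_0^wsP'(c+k+s)\,ds,\qquad N=\big(P(u)-P(c+k)\big)_+ .
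$$
On $\{w>0\}$ we have $\delta U\le c+k<u\le U$. Thus $\rho$ is comparable to $U^p$ there, and $\eta$ is comparable to $U^{p-1}w^2$. Differentiation gives $\eta_t=w\rho_t-Nc_t$. By \eqref{mu} and \eqref{e2},
$$
\frac d{dt}\int\eta\,dx+\int\rho|\nabla w|^2dx=\int\big(\nabla N\cdot\nabla c+N(c-\rho)\big)dx .
$$
On $\{w>0\}$ we have $\nabla N=P'(u)\nabla w+(P'(u)-P'(c+k))\nabla c$. So the integrand on the right is at most
$$
CU^{p-1}\big(G|\nabla w|+G^2\big)+CU^{p+1}\le\tfrac12\rho|\nabla w|^2+CU^{2p},
$$
and it vanishes almost everywhere outside $\{w>0\}$.

Let $\varphi(k)=\sup_{t_0\le t\le t_1}|\{\mu(\cdot,t)>k\}|$, and suppose that $\varphi(k)>0$. The Sobolev and H\"older inequalities give $\int w^2\le C\varphi(k)^{2/n}\int|\nabla w|^2$. Hence $Y=\int\eta\,dx$ satisfies
$$
Y'+C^{-1}U\varphi(k)^{-2/n}Y\le CU^{2p}\varphi(k),\qquad Y(t_0)=0 .
$$
It follows that $Y\le CU^{2p-1}\varphi(k)^{1+2/n}$. Therefore
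$$
(k'-k)^2\varphi(k')\le CU^p\varphi(k)^{1+2/n}\qquad\text{for }k'>k\ge\delta U .
$$
Stampacchia's iteration shows that $\varphi$ vanishes at $k=\delta U+CU^{p/2}\varphi(\delta U)^{1/n}$. By conservation of mass, $\varphi(\delta U)\le M_0/P(\delta U)\le CU^{-p}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Suppose that $\|\rho(t)\|_\infty\le\delta(T-t)^{-\beta}$ for $t$ close to $T$, where $0<\delta\le1$. By \eqref{D1} and \eqref{D2}, for $t$ close to $T$,
$$
\|u(t)\|_\infty+\|c(t)\|_\infty+\sqrt{T-t}\,G(t)\le C\delta^{1/p}(T-t)^{-\sigma},
$$
with $C=C(m,n)$. Fix such a time $t_0$, so close to $T$ that $S:=\delta^{1/p}(T-t_0)^{-\sigma}\ge1$. Note that $S^{p-1}(T-t_0)=\delta^{1/\beta}$.

If $u\le LS$ on $[t_0,t_1]$, then \eqref{D1} and \eqref{D2} give
$$
\|c\|_\infty+\sqrt{T-t_0}\,G\le C(1+L^p\delta^{1/\beta})S\qquad\text{on }[t_0,t_1].
$$
Lemma \ref{Qlem} then gives $u\le C_1(1+L^p\delta^{1/\beta})S$ on $[t_0,t_1]$. Here $C_1=C_1(m,n)\ge1$, and we may assume that $\|u(t_0)\|_\infty\le C_1S$. Take $L=4C_1$ and $\delta=L^{-p\beta}$. Then the bound $u\le LS$ improves to $u\le LS/2$. By continuity $u$ is bounded up to $T$, which is impossible. This proves \eqref{rate1} with $\delta_0=L^{-p\beta}$.

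Now let $m>\frac32-\frac1n$, which means that $\frac{p(n-2)}{2n}<1$. Fix $t_0\in(0,T)$ and put $H(t)=\sup_{[t_0,t]}\|c\|_\infty$. Since $u=c+\mu$, Lemma \ref{onesided} gives $U\le H+\delta U+o(U)$ as $t\to T$, for every $\delta\in(0,1)$. Thus $U\le(1+o(1))H$, and in particular $H\to\infty$. By \eqref{D1}, $H$ is locally Lipschitz and
$$
H'\le\kappa U^p\le(1+o(1))\,\kappa H^p .
$$
Integrating from $t$ to $T$ gives $\sigma H(t)^{-1/\sigma}\le(1+o(1))\kappa(T-t)$. This is the second inequality in \eqref{rate2}. Finally, \eqref{D1} implies
$$
\Lambda\le\liminf_{t\to T}(T-t)^\sigma H(t)\le\frac1\sigma\limsup_{t\to T}(T-t)^\beta\|\rho(t)\|_\infty,
$$
which is the first, since $\sigma\Lambda=(\frac m{2-m})^\beta$.
\end{proof}

\end{document}
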